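\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\h}{\hbar}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hel}{\mathrm{Hel}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

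\begin{document}

\title[Trapped and passing magnetic eigenfunctions]{Trapped and passing magnetic eigenfunctions in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the eigenfunctions of the semiclassical magnetic Laplacian on a closed three-manifold, for a non-vanishing field, at all energies from order $\h$ up to any positive power of $\h$. In this range a classical particle follows the field lines, and is either trapped between magnetic mirrors or passing. Assume that the field lines are ergodic and that the helicity is not zero. We prove that, for $\h$ outside a very small set, almost every eigenfunction either lives in the trapped region, or selects one magnetic moment and one direction and equidistributes on the corresponding ergodic component. This is Percival's conjecture for the guiding center dynamics, obtained without perturbing the metric or the field. For any non-vanishing field, we show that the helicity bounds from below the mean speed of the eigenvalues as functions of the field strength. Equality holds in the ergodic case. We also prove, for contact potentials, that the wells of excited Landau levels carry true eigenfunctions.
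\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and context}
In a strong magnetic field, a charged particle turns quickly around a field line, slides along it, and drifts slowly across it. Helffer, Kordyukov, Raymond and V\~u Ng\d{o}c \cite{HKRV} turned these three motions into three Birkhoff normal forms. They obtained the eigenvalues of the magnetic Laplacian just above the ground state when the intensity of the field has a non-degenerate minimum. Their work followed the two-dimensional analysis of \cite{RV} and the quasimodes of \cite{HK}, and it was extended to fields of constant rank in \cite{Mo}. The states so described oscillate on a short piece of one field line.

At higher energies a second population appears: particles that pass over all the maxima of the intensity and explore the manifold. Several Landau levels then share the same energies, some trapped and some passing. In this range the counting function of the eigenvalues is well understood \cite{CdV,De,Iv}. Our aim is to describe the eigenfunctions, and thus to extend the correspondence between classical motion and bound states from the bottom of a well to the whole guiding center regime.

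The closest results are the quantum ergodicity theorems for sub-Riemannian Laplacians, due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} in the contact case and to Savale \cite{Sa} in the quasi-contact case, where abnormal curves play the role of field lines. For magnetic Laplacians on surfaces, see \cite{MR,CL}. In \cite{CHT,Sa}, an ergodicity hypothesis drives almost all eigenfunctions to one measure. Here the classical flow is not ergodic, even when the field lines are. It has a regular region and a family of ergodic components.

For such mixed systems, Percival \cite{Pe} predicted that the eigenfunctions split into regular and irregular ones, in the proportions given by the Liouville measure; see \cite{Go} for a precise formulation. General arguments only show that a typical semiclassical measure is a mixture of ergodic components \cite{Ga,Ri}, and the difficulty is to exclude mixtures. Gomes \cite{Go} did this for almost every mushroom billiard in a one-parameter family, by moving the boundary as in Hassell's work \cite{Ha} (see also \cite{LZ}). In our main theorem the geometry is fixed and only $\h$ moves. The different components are then told apart by a topological invariant of the field, its helicity.

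\subsection{Magnetic geometry}
Let $(M,g)$ be a closed, connected, oriented Riemannian three-manifold with volume form $\dd q$. Let $A$ be a smooth real $1$-form, which we also view as a vector field. The magnetic field $B$ is the divergence free vector field defined by $\iota_B\dd q=\dd A$. \emph{We always assume that $b=|B|$ vanishes nowhere}, and we set
\[
X=B/b,\qquad b_+=\max b,\qquad \Hel=\int_MA\wedge\dd A=\int_MA(B)\,\dd q .
\]
The helicity $\Hel$ depends neither on the gauge nor on $g$. It measures the asymptotic linking of the field lines \cite{Ar86}. We say that the field lines are \emph{ergodic} if the flow of $B$ is ergodic for $\dd q$.

After averaging over the fast rotation, a particle is described by its position $q$, its velocity $v$ along $X$ and its magnetic moment $\mu$. The phase space, the energy and the generator of the \emph{guiding center flow} are
\[
\cP=M\times\R\times[0,\infty),\qquad e=v^2+\mu b(q),\qquad Z=2vX-\mu(Xb)\partial_v .
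\]
The flow preserves $e$, $\mu$ and the sets
\[
\cP^\pm=\{e>\mu b_+,\ \pm v>0\},\qquad \cP^{\tr}=\{e\leq\mu b_+\}.
\]
For $E>\mu b_+$, let $m^\pm_{E,\mu}$ be the probability measure on $\{(q,\pm\sqrt{E-\mu b(q)},\mu)\}$ whose projection on $M$ is
\begin{equation}\label{eq:m}
\frac1{T(E,\mu)}\,\frac{b\,\dd q}{\sqrt{E-\mu b}},\qquad T(E,\mu)=\int_M\frac{b\,\dd q}{\sqrt{E-\mu b}}\,.
\end{equation}
On this set the flow is a time change of the flow of $\pm B$. If the field lines are ergodic, each $m^\pm_{E,\mu}$ is therefore ergodic, while almost every trajectory in $\cP^\tr$ bounces between two points of a field line.

\subsection{Energy range and quantum limits}
We study $\mathcal L_\h=(-i\h\dd-A)^*(-i\h\dd-A)$ at energies of order $\rho^2$, where
\begin{equation}\label{eq:range}
\h^{1/2}\leq\rho\leq\h^\delta
\end{equation}
and $\delta\in(0,\frac12]$ is fixed but arbitrary. We put $\kappa=\h/\rho^2$ and $H=\rho^{-2}\mathcal L_\h$. The eigenvalues of $H$ are $E_1\leq E_2\leq\dots$, and $(\psi_j)$ is any orthonormal basis of eigenfunctions. For a real vector field $Y$, let
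\[
\Pi_Y=\rho^{-1}\big(-i\h Y-A(Y)-\tfrac{i\h}2\dv Y\big).
\]
The parallel velocity and the magnetic moment are quantized by
\[
V=\Pi_X,\qquad \hat\mu=b^{-1/2}(H-V^2)b^{-1/2}.
\]
A \emph{symbol} is a polynomial $p=\sum f_{kl}(q)v^k\mu^l$ with smooth coefficients, and $\Op(p)=\sum f_{kl}V^k\hat\mu^l$. A compactly supported measure $m$ on $\cP$ is a \emph{quantum limit} of a sequence of unit vectors $u$ if, along a subsequence, $\ps{\Op(p)u}{u}\to\int p\,\dd m$ for all symbols $p$.

A \emph{regime} consists of a sequence of pairs $(\h,\rho)$ satisfying \eqref{eq:range}, with $\h\to0$ and $\kappa\to\kappa_0\in[0,1]$, and of an interval $I=[E_-,E_+]\subset[0,\infty)$. The Liouville measure is $b\,\dd q\,\dd v\,\dd\mathfrak n(\mu)$, where $\mathfrak n$ is the Lebesgue measure if $\kappa_0=0$, and $\mathfrak n=2\kappa_0\sum_{k\geq0}\delta_{(2k+1)\kappa_0}$ otherwise. We require that $\{e\in I\}$ has positive Liouville measure. We denote by $\bL$ the normalized restriction of this measure to $\{e\in I\}$, and we set $J=\{j: E_j\in I\}$.

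\subsection{Informal description of the results}
We first correct $\hat\mu$ into a global differential operator that commutes with $H$ to any order in $\rho$. This gives a basis of very accurate joint quasimodes. On a passing quasimode, the sign of $v$ is a second approximate symmetry, and we represent it by a differential operator too.

A true eigenfunction could still mix quasimodes of different types with almost equal energies. To exclude this, we let the field strength $1/\h$ vary. The speed of an eigenvalue is proportional to the \emph{current} $\ps{\Pi_A\psi}{\psi}$, whose symbol is
\[
w=vA(X).
\]
A concavity argument shows that, for most $\h$, all the states in a tight cluster of eigenvalues have the same current. On the other hand,
\begin{equation}\label{eq:current}
\int w\,\dd m^\pm_{E,\mu}=\pm\frac{\Hel}{T(E,\mu)},
\end{equation}
the function $T$ is strictly increasing in $\mu$, and bouncing trajectories carry no mean current. So, when $\Hel\neq0$, the current determines the type.

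\subsection{A semiclassical description of the eigenfunctions}
Fix an integer $N\geq1$, as large as we wish. Theorem~\ref{th:flat} below provides a set $\cE\subset(0,1]$, depending only on $(g,A,N)$, whose Lebesgue measure satisfies
\begin{equation}\label{eq:small}
|\cE\cap(0,r)|=\OO(r^N).
\end{equation}

\begin{theo}\label{th:main}
Assume that the field lines are ergodic and that $\Hel\neq0$. In every regime with $\h\notin\cE$, the set $J$ contains disjoint subsets $J^+,J^-,J^\tr$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\#J^\bullet/\#J\to\bL(\cP^\bullet)$ for $\bullet\in\{+,-,\tr\}$. In particular, the union of the three sets has density one.
\item There are numbers $\mu_j\in[0,E_j/b_+)$, $j\in J^\pm$, such that for every symbol $p$,
\[
\max_{j\in J^\pm}\Big|\ps{\Op(p)\psi_j}{\psi_j}-\int p\,\dd m^\pm_{E_j,\mu_j}\Big|\to0 .
\]
Moreover $\frac1{\#J}\sum_{j\in J^\pm}\delta_{(E_j,\mu_j)}$ converges weakly to the image of $\bL|_{\cP^\pm}$ by $(e,\mu)$.
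\item Every quantum limit of a sequence of eigenfunctions with indices in $J^\tr$ is carried by $\cP^\tr$.
\end{enumerate}
\end{theo}

Thus $|\psi_j|^2\dd q$ is close to \eqref{eq:m} for $j\in J^\pm$. When $\kappa_0>0$, a typical passing eigenfunction occupies a single Landau level. When $\kappa_0=0$, it selects one component out of a continuum.

\begin{rem}
The hypotheses hold on an open set of data. Let $M$ be the unit tangent bundle of a closed hyperbolic surface, let $A$ be $C^2$-close to the Liouville form, and let $g$ be any metric. Then $A\wedge\dd A$ does not vanish, and $B$ is a volume preserving Anosov field, hence ergodic \cite{An}. If $\kappa_0=0$ and $b$ is not constant, the three families all have positive density.
\end{rem}

The second result needs no assumption on the field lines. Let $\Lambda_j(\beta)>0$ be the $j$-th eigenvalue of $(-i\dd-\beta A)^*(-i\dd-\beta A)$, and let $\partial_\beta$ denote the right derivative.

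\begin{theo}\label{th:hel}
Let $1<\gamma<2$. As $\beta\to\infty$ with $1/\beta\notin\cE$,
\[
\liminf\ \frac1{\#\{j:\Lambda_j\leq\beta^\gamma\}}\sum_{\Lambda_j\leq\beta^\gamma}\big|\partial_\beta\sqrt{\Lambda_j}\big|\ \geq\ \frac{|\Hel|}{2b_+\operatorname{Vol}(M)}\,.
\]
If the field lines are ergodic, the limit exists and equality holds.
\end{theo}

\begin{rem}
The Weyl law \eqref{eq:weyl} with $\kappa=1$ determines $\int b/\sinh(tb)\,\dd q$ for $t>0$, by a Laplace transform. This gives the even moments of $b$, hence $\operatorname{Vol}(M)$ and $b_+$. Among ergodic fields, $|\Hel|$ is therefore determined by the eigenvalues $\Lambda_j(\beta)$.
\end{rem}

\begin{rem}
Our classical limit is the guiding center flow, and nothing is claimed at a fixed positive energy of $\mathcal L_\h$. As in the formulation of \cite{Go}, the regular eigenfunctions are located in the regular region, but not on individual invariant tori.
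\end{rem}

\subsection{Organization of the paper}
Section~\ref{s:results} states the two tools and two further theorems, which concern \emph{all} eigenfunctions. Section~\ref{s:moment} constructs the magnetic moment, Section~\ref{s:limits} studies quantum limits, and Section~\ref{s:direction} deals with the current and the direction of motion. The proofs are completed in Section~\ref{s:proofs}. The Weyl law is proved in the appendix.

\section{Statements of the main results}\label{s:results}

\subsection{Magnetic moment and current}
We regard $\kappa,\rho\in(0,1]$ as independent parameters, with $\h=\kappa\rho^2$. Let $\cA$ be the algebra of families of differential operators generated by $\kappa$, $\rho$, the smooth functions and the $\Pi_Y$. We write $S\equiv T$ when $S-T\in\rho\cA$.

\begin{theo}\label{th:moment}
For every $R\geq1$ there is a symmetric $\hat\mu_R\in\cA$ such that $\hat\mu_R\equiv\hat\mu$ and $[H,\hat\mu_R]\in\rho^R\cA$.
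\end{theo}

This is a quantum version of Kruskal's adiabatic invariant \cite{Kr}. Formal expansions of this kind appear in physics \cite{Ma}, and a microlocal version near a point is the first normal form of \cite{HKRV}. We need it globally, and uniformly in $\kappa$.

\begin{theo}\label{th:flat}
There is a set $\cE$ satisfying \eqref{eq:small} such that the following holds for small $\h\notin\cE$, under \eqref{eq:range}. If $E\leq E_++1$ and $u,u'$ are unit vectors in the spectral subspace of $H$ for $[E-\h^{N+11},E+\h^{N+11}]$, then
\[
|\ps{\Pi_Au}{u}-\ps{\Pi_Au'}{u'}|\leq C\h .
\]
\end{theo}

\subsection{Permanent confinement}
The wells of an excited Landau level carry quasimodes \cite{HK}. Conservation of energy allows such a state to fall to a lower level and leave the well, so Agmon estimates do not apply. The next theorem shows that these wells carry true eigenfunctions. It does not assume ergodicity.

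\begin{theo}\label{th:wells}
Assume that $A\wedge\dd A$ vanishes nowhere, and consider a regime with $\rho=\h^{1/2}$ and $\h\notin\cE$. Let $\nu\geq3$ be an odd integer such that $(\nu-2)b_+<E_-$ and such that $\cW=\{\nu b\leq E_+\}$ contains no complete field line. Then there is a subset $J^\tr\subset J$ such that $\#J^\tr/\#J\to\bL(\mu\geq\nu)$ and, for small $\h$:
\begin{enumerate}[(a)]
\item for any neighborhood $\Omega$ of $\cW$, all unit vectors in the span of $(\psi_j)_{j\in J^\tr}$ are $\OO(\h^N)$ in $L^2(M\setminus\Omega)$;
\item for all $j\in J\setminus J^\tr$ we have $|\ps{\Pi_A\psi_j}{\psi_j}|\geq c$, for some constant $c>0$.
\end{enumerate}
\end{theo}

For instance, the assumptions on $\nu$ hold with $\nu=3$ if $b$ has a unique minimum $b_0>b_+/3$ and $I$ is a short interval just above $3b_0$. The span in (a) is invariant under the Schr\"odinger evolution, so its elements stay in the well forever, up to $\OO(\h^N)$.

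Classically, the magnetic moment is almost conserved for all times in axially symmetric traps \cite{Ar63}, and for exponentially long times in analytic fields without symmetry \cite{BS}. If we allow one parameter in the metric, the quantum magnetic moment is almost conserved for all times in \emph{any} non-vanishing field. For $s\in[0,1]$, let $g_s$ be the metric obtained from $g$ by multiplying its restriction to $X^\perp$ by $b/(b+s)$.

\begin{theo}\label{th:forever}
For almost every $s$ there is a set $\cE_s$ satisfying \eqref{eq:small} such that the operators built with $g_s$ satisfy, for small $\h\notin\cE_s$ and under \eqref{eq:range},
\[
\sup_{t\in\R}\big\|(e^{itH}\hat\mu e^{-itH}-\hat\mu)\mathbf 1_{[0,E_+]}(H)\big\|\leq C\rho .
\]
\end{theo}

\section{The magnetic moment}\label{s:moment}

\subsection{The algebra of observables}
The operators $\Pi_Y$ are symmetric, and
\begin{equation}\label{eq:comm}
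\begin{gathered}
{}[\Pi_Y,f]=-i\kappa\rho\,Yf,\qquad \Pi_{fY}=f\Pi_Y-\tfrac i2\kappa\rho\,Yf,\\
[\Pi_Y,\Pi_{Y'}]=i\kappa\,\dd A(Y,Y')-i\kappa\rho\,\Pi_{[Y,Y']}.
\end{gathered}
\end{equation}
All commutators thus lie in $\kappa\cA$, and we set $\{S,T\}=\kappa^{-1}[S,T]$. Since $\dd A(X,\cdot)=0$, the brackets of $V$ and of functions with any element lie in $\rho\cA$.

Let $U$ be an open set with a direct orthonormal frame $(e_1,e_2,X)$, and let $\Pi_j=\Pi_{e_j}$. Over $U$, each element of $\cA$ is uniquely a finite sum $\sum f_\alpha\Pi_1^{\alpha_1}\Pi_2^{\alpha_2}V^{\alpha_3}$ with $f_\alpha\in C^\infty(U)[\kappa,\rho]$. We have $H=\Pi_1^2+\Pi_2^2+V^2+\kappa^2\rho^2f_0$ for some function $f_0$. With $a_0=b^{-1/2}(\Pi_1+i\Pi_2)$, we find
\[
\{a_0,a_0^*\}\equiv2,\qquad \hat\mu\equiv a_0^*a_0+\kappa,\qquad H\equiv V^2+b\hat\mu .
\]
Modulo $\rho$, the ring $\mathcal R=C^\infty(U)[\kappa,V]$ is central, and the monomials $a_0^{*k}a_0^l$ form a basis over it. In this basis $\{\cdot,a_0^*\}$ and $\{a_0,\cdot\}$ act as $2\partial/\partial a_0$ and $2\partial/\partial a_0^*$. The term $T=z\,a_0^{*k}a_0^l$, $z\in\mathcal R$, is said to have \emph{weight} $k-l$, and
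\begin{equation}\label{eq:weight}
\{H,T\}\equiv b\{\hat\mu,T\}\equiv2(k-l)\,b\,T .
\end{equation}

Let $\|u\|_k=\|(1+H)^ku\|$. We write $u=\OO_\infty(r)$ when $\|u\|_k\leq C_kr$ for all $k$.

\begin{lemma}\label{l:sob}
For $T\in\cA$ there are $k,C$ such that $\|Tu\|\leq C\|u\|_k$ for all $\kappa,\rho\in(0,1]$. Hence $\cA$ preserves the property $u=\OO_\infty(r)$.
\end{lemma}

\begin{proof}
Using a partition of unity, choose vector fields $Y_i$ with $\sum Y_i\otimes Y_i=g^{-1}$ and $Y_1=X$. They generate all vector fields over $C^\infty(M)$, and $H=\sum\Pi_{Y_i}^2+\kappa^2\rho^2f_1$ for some function $f_1$. Let $|u|_n^2$ be the sum of the $\|\Pi_{Y_{i_1}}\cdots\Pi_{Y_{i_l}}u\|^2$ over $l\leq n$. By \eqref{eq:comm}, exchanging two factors produces shorter words with bounded coefficients. Therefore $|u|_n^2\leq\ps{H^nu}{u}+C|u|_n|u|_{n-1}$, and $|u|_n\leq C\|u\|_{n/2}$ by induction. For the last claim, note that $(1+H)^kT\in\cA$.
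\end{proof}

The constants are uniform when the coefficients of $T$ vary in a bounded subset of $C^\infty$.

\subsection{Birkhoff procedure in formal series}
Let $\hA$ be the $\rho$-adic completion of the algebra over $U$. We call $a\in\hA$ \emph{canonical} if $a\equiv a_0$ and $\{a,a^*\}=2$. We then put $\mu_a=a^*a+\kappa$, and we say that $T$ has \emph{$a$-weight} $n$ if $\{\mu_a,T\}=2nT$.

\begin{lemma}\label{l:exist}
If $a$ is canonical, each $T\in\hA$ is uniquely a convergent sum $\sum T_n$ of elements of $a$-weight $n$, and the elements of $a$-weight $-1$ lie in $\hA a$. There is a canonical $a$ such that $[H,\mu_a]=0$.
\end{lemma}

\begin{proof}
\emph{Canonical elements exist.} Suppose that $\{a,a^*\}=2+\rho^rS$ with $r\geq1$. Then $S=S^*$. Choose $T$ with $\{T,a_0^*\}\equiv-S/2$. Taking adjoints gives $\{a_0,T^*\}\equiv-S/2$, so $a+\rho^rT$ is canonical modulo $\rho^{r+1}$. We iterate, starting from $a_0$.

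\emph{Weights.} Let $a$ be canonical. The derivations $\{\cdot,a^*\}$ and $\{a,\cdot\}$ commute. Suppose that $\{z,a^*\}=\rho^rF$ and $\{a,z\}=\rho^rF'$ with $r\geq1$. Then $\partial F/\partial a_0^*\equiv\partial F'/\partial a_0$. By the Poincar\'e lemma for polynomials, there is $T$ such that both brackets of $z-\rho^rT$ lie in $\rho^{r+1}\hA$. Hence each element of $\mathcal R$ is congruent to an element $z$ that commutes with $a$ and $a^*$. By induction on the power of $\rho$, each element of $\hA$ is a convergent sum of terms $\rho^ra^{*k}za^l$ with such $z$. This term has $a$-weight $k-l$. The decomposition is unique because distinct weights are distinct eigenvalues of $\{\mu_a,\cdot\}$. In weight $-1$ we have $l\geq1$.

\emph{Normal form.} Suppose that $H=H_0+\rho^r\sum_{n\neq0}F_n$, where $H_0$ has $a$-weight $0$ and $F_n$ has $a$-weight $n$. This holds with $r=1$, and $F_n^*=F_{-n}$. We can thus choose $G=-G^*$ with $G\equiv-\sum(2nb)^{-1}F_n$. Then $\Phi=\exp(\rho^r\{G,\cdot\})$ is a $*$-automorphism of $\hA$. By \eqref{eq:weight},
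\[
\Phi^{-1}(H)=H+\rho^r\{H,G\}=H_0\quad\text{modulo }\rho^{r+1}.
\]
So $\Phi(a)$ is canonical, equals $a$ modulo $\rho^r$, and satisfies our assumption with $r+1$ in place of $r$. We pass to the limit.
\end{proof}

\begin{lemma}\label{l:unique}
Let $a,a'$ be canonical, for possibly different frames. If $\mu_a$ and $\mu_{a'}$ commute with $H$, then $\mu_a=\mu_{a'}$.
\end{lemma}

\begin{proof}
If $T=\rho^rT'$ with $T'\notin\rho\hA$, we call the class of $T'$ modulo $\rho$ the leading term of $T$. If $T$ has $a$-weight or $a'$-weight $n$, its leading term has weight $n$.

Since $H$ commutes with $\mu_a$, each $a$-weight component of $\mu_{a'}$ commutes with $H$. Applying \eqref{eq:weight} to leading terms shows that the components of non-zero weight vanish. Hence $[\mu_a,\mu_{a'}]=0$. If $T$ has $a'$-weight $n$, then so do its $a$-weight components $T_l$, and the leading term of $T_l$ has both weights $l$ and $n$. So $T_l=0$ for $l\neq n$. By symmetry, the two notions of weight coincide.

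It follows that $a'\in\hA a$, and that $D=\mu_a-\mu_{a'}$ commutes with $a^*$. Also $D=a^*a-a'^*a'\in\hA a$. If $D\neq0$, its leading term is a non-zero right multiple $Ta_0$ which is killed by $\partial/\partial a_0$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moment}]
Cover $M$ by finitely many sets $U$. The series $\mu_a$ of Lemma~\ref{l:exist} agree on overlaps, by Lemma~\ref{l:unique}. Truncate them modulo $\rho^R$, glue the truncations by a partition of unity, and take the symmetric part. The result is locally equal to $\mu_a$ modulo $\rho^R$.
\end{proof}

\subsection{Spectral reduction to joint quasimodes}\label{s:joint}
From $\mathcal L_\h\geq-\frac12\h^2\Delta-\sup|A|^2$ we see that $\mathcal L_\h$ has $\OO(\h^{-3})$ eigenvalues below $1$. Let $K=N+12$, and fix $R$ with $\delta R\geq2K+6$. Cut the spectrum of $H$ into \emph{clusters} at each gap longer than $\h^{K+4}$. We only consider the clusters that meet $I$. For small $\h$, their diameter is at most $\h^K$.

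Let $P$ be the spectral projection of a cluster, and let $\psi_j$ belong to its range. Then
\[
(1-P)\hat\mu_R\psi_j=(H-E_j)^{-1}(1-P)[H,\hat\mu_R]\psi_j=\OO_\infty(\rho^R\h^{-K-4}).
\]
Since $P$ has rank $\OO(\h^{-3})$, we get $(1-P)\hat\mu_Ru=\OO_\infty(\h^K)$ for all unit vectors $u$ in its range. We diagonalize $P\hat\mu_RP$ and label its eigenvectors by the indices of the cluster. This gives an orthonormal family $(u_j)$, spanning in each cluster the same space as $(\psi_j)$, and bounded real numbers $\nu_j$, such that
\begin{equation}\label{eq:joint}
(H-E_j)u_j=\OO_\infty(\h^K),\qquad(\hat\mu_R-\nu_j)u_j=\OO_\infty(\h^K).
\end{equation}
Put $G_j=b(\hat\mu_R-\nu_j)-(H-E_j)$. There is a fixed $S\in\cA$ such that
\begin{equation}\label{eq:G}
G_j=E_j-\nu_jb-V^2+\rho S,\qquad G_ju_j=\OO_\infty(\h^K).
\end{equation}

\section{Quantum limits}\label{s:limits}

We work in a regime. By a \emph{quasimode} of energy $E\leq E_++1$ we mean a unit vector in the spectral subspace of $H$ for $[E-\h^2,E+\h^2]$. The $\psi_j$ and the $u_j$ are quasimodes. For a measure $m$, we write $c(m)=\int w\,\dd m$.

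\begin{proposition}\label{p:limit}
A sequence of quasimodes $u$ with energies $E\to E_0$ has a quantum limit $m$. This is a probability measure carried by $\{e=E_0\}$ and invariant under the guiding center flow. Along the corresponding subsequence, for every symbol $p$,
\begin{equation}\label{eq:w}
\ps{\Pi_Au}{\Op(p)u}\to\int w\bar p\,\dd m .
\end{equation}
If $\kappa_0>0$ and $m$ is carried by $\{\mu=\nu\}$, then $\nu$ is an odd multiple of $\kappa_0$.
\end{proposition}

\begin{proof}
\emph{Existence.} Modulo $\rho\cA$, the map $\Op$ is multiplicative and commutes with taking adjoints. By Lemma~\ref{l:sob} and a diagonal extraction, we may assume that $\ell(p)=\lim\ps{\Op(p)u}{u}$ exists for all $p\in C^\infty(M)[v]$. For such $p$ we have $[H,\Op(p)]\in\kappa\rho\cA$, so $(H-E)\Op(p)u\to0$. As $V^2\leq H+\OO(\rho^2)$, we obtain, for $f\in C^\infty(M)$,
\[
\ell(|p|^2)\geq0,\qquad\ell(|fp|^2)\leq\sup|f|^2\,\ell(|p|^2),\qquad\ell(v^2|p|^2)\leq E_0\,\ell(|p|^2).
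\]
On the Hilbert space defined by the form $\ell(p\bar p')$, multiplications by $v$ and by real functions are thus bounded, self-adjoint and commuting. By the spectral theorem, $\ell$ is a probability measure on $M\times\{v^2\leq E_0\}$. We lift it to $\cP$ by setting $\mu=(E_0-v^2)/b$. The lift $m$ is a quantum limit, because $\hat\mu u=b^{-1}(E-V^2)u+\OO_\infty(\rho)$.

\emph{Non-zero weights.} Let $T\in\cA$ be supported in a set $U$ and have weight $n\neq0$ modulo $\rho$. By \eqref{eq:weight}, $T\equiv\{H,(2nb)^{-1}T\}$, so $\ps{Tu}{u}=\OO(\rho+\h^2/\kappa)\to0$. Locally $\Pi_A\equiv A(X)V+A(e_1)\Pi_1+A(e_2)\Pi_2$, and $\Pi_1,\Pi_2$ only contain the weights $\pm1$. This gives \eqref{eq:w}.

\emph{Invariance.} Let $p\in C^\infty_c(U)[v]$ and $\mathcal D=\frac i{\kappa\rho}[H,\cdot]$. Since $\kappa\rho\geq\h$, we have $\ps{\mathcal D(\Op(p))u}{u}\to0$. By \eqref{eq:comm},
\[
\mathcal Df\equiv2(Xf)V+2\sum_{j=1,2}(e_jf)\Pi_j,\qquad
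\mathcal DV\equiv\sum_{j=1,2}\big(\Pi_j\Pi_{[e_j,X]}+\Pi_{[e_j,X]}\Pi_j\big).
\]
For $j,k\in\{1,2\}$, the part of weight zero of $\Pi_j\Pi_k+\Pi_k\Pi_j$ is $\delta_{jk}b\hat\mu$. Moreover $\sum_jg([e_j,X],e_j)=\dv X=-Xb/b$, since $\dv(bX)=0$. The parts of weight zero of $\mathcal Df$ and $\mathcal DV$ are therefore $2(Xf)V$ and $-(Xb)\hat\mu$. By the Leibniz rule, $\int Zp\,\dd m=0$. The compact set $\{e=E_0\}$ is invariant and is parametrized by $(q,v)$. By a partition of unity and $C^1$ approximation by polynomials in $v$, the measure $m$ is invariant.

\emph{Landau levels.} We have $a_0^{*n}a_0^n\equiv\prod_{k<n}(\hat\mu-(2k+1)\kappa)$. The inequality $\|a_0^nfu\|^2\geq0$, for $f\in C_c^\infty(U)$, then gives $\prod_{k<n}(\nu-(2k+1)\kappa_0)\geq0$ for all $n$. If $\nu$ were not an odd multiple of $\kappa_0$, one of these products would be negative.
\end{proof}

The next statement is a phase space form of the Weyl laws of \cite{CdV,De}. It is proved in the appendix.

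\begin{proposition}\label{p:weyl}
For every symbol $p$ and every compact interval $I'$,
\begin{equation}\label{eq:weyl}
(\kappa\rho)^3\sum_{E_j\in I'}\ps{\Op(p)\psi_j}{\psi_j}\to\frac1{8\pi^2}\int_{\{e\in I'\}}p\,b\,\dd q\,\dd v\,\dd\mathfrak n(\mu).
\end{equation}
\end{proposition}

The sets $\{e=E\}$ and $\{e=\mu b_+\}$ have Liouville measure zero. In particular, the clusters that meet $I$ without being contained in it have $o(\#J)$ elements.

\section{The direction of motion}\label{s:direction}

\subsection{Clusters have a well defined speed}
The idea that a perturbation is almost scalar on a cluster which does not split is due to Dietlein and Elgart \cite[Section 3]{DE}. The following version uses concavity and needs no spectral gap.

\begin{lemma}\label{l:flat}
Let $\tau\in(0,1)$ and $\theta>0$. Let $P(t)$, $t\in[-\tau,1+\tau]$, be semibounded self-adjoint operators with compact resolvent and a common form domain. Assume that there are symmetric forms $W(t)$ such that
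\[
P(t')\leq P(t)+(t'-t)W(t)+C_1(t'-t)^2,
\]
and that $|\ps{W(t)\psi}{\psi}|\leq C_1$ for the first $n_0$ normalized eigenfunctions of $P(t)$. Then the following holds for $t\in[0,1]$ outside a set of measure at most $4C_1n_0^2\tau/\theta$. If an interval of length $\eta$ only contains eigenvalues of index at most $n_0$, and $u,u'$ are unit vectors in its spectral subspace, then
\[
|\ps{W(t)u}{u}-\ps{W(t)u'}{u'}|\leq\theta+2\eta/\tau .
\]
\end{lemma}

\begin{proof}
For $n\leq n_0$, let $S_n(t)$ be the sum of the first $n$ eigenvalues. It is the minimum of $\Tr QP(t)$ over the orthogonal projections $Q$ of rank $n$. Using the minimizer at $t$ as a test projection at $t'$, we see that $S_n$ is $C_1n$-Lipschitz. Put
\[
\Delta_n(t)=2S_n(t)-S_n(t+\tau)-S_n(t-\tau)+2C_1n\tau^2 .
\]
Suppose that $\Tr QP(t)$ and $\Tr Q'P(t)$ are at most $S_n(t)+\eta$. Testing with $Q$ at $t+\tau$ and with $Q'$ at $t-\tau$ gives
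\begin{equation}\label{eq:concave}
\tau\Tr(Q'-Q)W(t)\leq\Delta_n(t)+2\eta .
\end{equation}
Taking $Q=Q'$ and $\eta=0$ shows that $\Delta_n\geq0$. With $D(t)=S_n(t)-S_n(t-\tau)$, we have
\[
\int_0^1\Delta_n=\int_0^\tau D-\int_1^{1+\tau}D+2C_1n\tau^2\leq4C_1n\tau^2 .
\]
By Markov's inequality, $\Delta_n\leq\theta\tau$ for all $n\leq n_0$ outside a set of the stated measure. Now let $n$ be the first index in the interval. Apply \eqref{eq:concave} to the projections on the span of the first $n-1$ eigenfunctions and $u$, respectively $u'$. Then exchange $u$ and $u'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Let $\beta=1/\h$ and $P(\beta)=(-i\dd-\beta A)^*(-i\dd-\beta A)=\beta^2\rho^2H$. Then
\begin{equation}\label{eq:beta}
P(\beta+\tau)=P(\beta)-2\tau\beta\rho\,\Pi_A+\tau^2|A|^2,
\end{equation}
and $\rho\Pi_A$ does not depend on $\rho$. Let $\beta\in[k,k+1]$, with $k$ a large integer. The number of eigenvalues below $\beta^2$ is at most some $n_0=\OO(k^3)$. By comparison with $-\Delta$, the first $n_0$ eigenvalues are $\OO(k^2)$, so Lemma~\ref{l:flat} applies with $C_1=\OO(k)$.

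Choose $\theta=k^{-1}$ and $\tau=k^{-N-8}$. The excluded values of $\beta$ in $[k,k+1]$ have measure $\OO(k^{-N})$, and their inverses, for all $k$, form a set $\cE$ satisfying \eqref{eq:small}. An interval of length $2\h^{N+11}$ for $H$ has length $\eta\leq2k^{-N-9}$ for $P(\beta)$. The lemma gives $2\beta\rho\,|\ps{\Pi_Au}{u}-\ps{\Pi_Au'}{u'}|\leq5/k$, and $\beta\rho\geq1$.
\end{proof}

\subsection{A second approximate symmetry}

\begin{proposition}\label{p:sign}
In a regime with $\h\notin\cE$, let $m$ be a quantum limit of a sequence of vectors $u_j$. Then $m$ is carried by a single level $\{e=E,\ \mu=\nu\}$, where $(E,\nu)=\lim(E_j,\nu_j)$. If $\nu b_+<E$, then
\begin{equation}\label{eq:rule}
\int w\sgn(v)\,\dd m=c(m)\int\sgn(v)\,\dd m .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:joint}, $(\hat\mu-\nu_j)u_j=\OO_\infty(\rho)$, which gives the first claim. Assume that $\nu b_+<E$. The functions $\omega_j=(E_j-\nu_jb)^{1/2}$ are then smooth, and converge in $C^\infty$ to a positive function $\omega$. Put $y=\omega_j^{-1}V$ and $x=1-y^2$. All the estimates below are uniform in $j$.

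We have $[y,\cA]\subset\rho\cA$, and $x\in\cA G_j+\rho\cA$ by \eqref{eq:G}. Hence $xT\equiv Tx\in\cA G_j+\rho\cA$ for all $T\in\cA$. Left multiplication by $x$ therefore maps $\cA G_j+\rho^k\cA$ into $\cA G_j+\rho^{k+1}\cA$. Consequently
\begin{equation}\label{eq:xk}
x^ku_j=\OO_\infty(\rho^k+\h^K).
\end{equation}

Fix $r$ with $\delta r\geq K$. Let $\chi$ be the odd polynomial such that $\chi(1)=1$ and $\chi'(t)$ is proportional to $(1-t^2)^r$. Set $\sigma=\chi(y)$. We have the finite expansion
\[
[\sigma,H]=\sum_{k\geq1}\frac1{k!}\,(\operatorname{ad}_y^kH)\,\chi^{(k)}(y).
\]
Here $\operatorname{ad}_y^kH\in\rho^k\cA$, and $\chi^{(k)}(y)$ is a multiple of $x^{r+1-k}$ for $k\leq r+1$. By \eqref{eq:xk} and \eqref{eq:joint},
\[
(H-E_j)\sigma u_j=\OO_\infty(\rho^{r+1}+\h^K)=\OO_\infty(\h^K).
\]

Let $P_0$ be the spectral projection of $H$ for $[E_j-\h^{N+11},E_j+\h^{N+11}]$. Then $P_0u_j=u_j$, and $\|(1-P_0)\sigma u_j\|=\OO(\h)$ because $K=N+12$. Let $c_j=\ps{\Pi_Au_j}{u_j}$. By Theorem~\ref{th:flat}, the self-adjoint operator $P_0(\Pi_A-c_j)P_0$ has norm $\OO(\h)$. Hence
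\[
\ps{\Pi_Au_j}{\sigma u_j}=c_j\ps{u_j}{\sigma u_j}+\OO(\h).
\]
Now $\sigma\equiv\Op(\chi(v/\omega_j))$. On the support of $m$ we have $v=\pm\omega$, so $\chi(v/\omega)=\sgn v$ there. We pass to the limit with \eqref{eq:w}.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Statistics of the quantum limits}
Fix a regime with $\h\notin\cE$. As in \cite{Ri}, we consider the distribution of the quantum limits. Choose a sequence of symbols $(p_n)$, containing $v$, $\mu$ and $w$, which is dense among the symbols of each degree for the uniform norm of the coefficients. To a quasimode $u$ of energy $E$ we associate the point $(E,(\ps{\Op(p_n)u}{u})_n)$. These points lie in a fixed product $\fX$ of compact discs, which is compact and metrizable. We choose $\fX$ large enough to contain the points $(E,(\int p_n\dd m)_n)$, where $E\leq E_++1$ and $m$ is a probability measure on $\{e=E\}$. We identify such a point with $m$ and write $E=E(m)$.

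Along a subsequence, the empirical measures of $(\psi_j)_{j\in J}$ and of $(u_j)_{j\in J}$ converge weakly to probability measures $\bP$ and $\bP'$ on $\fX$. By Proposition~\ref{p:limit}, the supports of $\bP$ and $\bP'$ consist of quantum limits of the $\psi_j$ and of the $u_j$, respectively.

Let $\varphi\in C(\R)$ and let $p$ be a symbol. By Theorem~\ref{th:flat}, the current is constant up to $\OO(\h)$ on the unit vectors of a cluster. The trace of $\Op(p)$ over a cluster does not depend on the basis. Summing over the clusters and using \eqref{eq:w}, we get
\begin{equation}\label{eq:transfer}
\int\varphi(c(m))\Big(\int p\,\dd m\Big)\dd\bP(m)=\int\varphi(c(m))\Big(\int p\,\dd m\Big)\dd\bP'(m).
\end{equation}
Taking $\varphi=1$ and using Proposition~\ref{p:weyl}, we find
\begin{equation}\label{eq:bary}
\int m\,\dd\bP(m)=\int m\,\dd\bP'(m)=\bL .
\end{equation}

Define $\bar w=\pm\Hel/T(e,\mu)$ on $\cP^\pm$ and $\bar w=0$ on $\cP^\tr$.

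\begin{lemma}\label{l:typical}
Assume that the field lines are ergodic. For $\bP$-almost every $m$, the restrictions $m|_{\cP^\pm}$ are superpositions of measures $m^\pm_{E(m),\mu}$, we have $m(e=\mu b_+)=0$, and
\begin{equation}\label{eq:const}
\bar w=c(m)\quad m\text{-almost everywhere}.
\end{equation}
The same holds for $\bP'$-almost every $m$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem, the time averages of continuous functions along the trajectory of $\bL$-almost every point of $\cP^\pm$ converge to their integrals against $m^\pm_{e,\mu}$.

For almost every $q$, both halves of the field line through $q$ are dense in $M$. So, for $\bL$-almost every point with $e<\mu b_+$, both halves meet the forbidden open set $\{\mu b>e\}$. The trajectory then stays on a compact segment of the field line. As $\int_0^tw\,\dd t'$ is half the integral of $A$ along the path, it is bounded, and the time average of $w$ is zero.

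By \eqref{eq:bary}, a set of full $\bL$-measure has full $m$-measure for almost every $m$. Since $m$ is invariant, dominated convergence gives the first assertion and, with \eqref{eq:current}, $c(m)=\int\bar w\,\dd m$. The second assertion also follows from \eqref{eq:bary}. If $\Hel=0$, then $\bar w=0$ and we are done.

Assume that $\Hel\neq0$. By Proposition~\ref{p:sign}, $\bP'$-almost every $m$ lies on a single level $(E,\nu)$. If $E<\nu b_+$, both sides of \eqref{eq:const} vanish. Otherwise $m=\alpha m^+_{E,\nu}+(1-\alpha)m^-_{E,\nu}$ for some $\alpha\in[0,1]$, and \eqref{eq:rule} reads
\[
\frac{\Hel}{T(E,\nu)}=(2\alpha-1)^2\,\frac{\Hel}{T(E,\nu)} .
\]
Thus $\alpha\in\{0,1\}$, and \eqref{eq:const} holds for $\bP'$-almost every $m$.

In other words, the measure $\int m\otimes\delta_{c(m)}\,\dd\bP'(m)$ on $\cP\times\R$ is carried by the graph of $\bar w$. By \eqref{eq:transfer}, it is equal to $\int m\otimes\delta_{c(m)}\,\dd\bP(m)$. Hence \eqref{eq:const} holds for $\bP$-almost every $m$.
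\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
At fixed energy, $\bar w$ takes distinct non-zero values on distinct passing components, and it vanishes on $\cP^\tr$. By Lemma~\ref{l:typical}, $\bP$-almost every $m$ is thus either equal to one measure $m^\pm_{E,\mu}$, or carried by $\{e<\mu b_+\}$.

On $\fX$, let $\bar v$ be the real part of the coordinate attached to $v$, and let $\bar\mu$ be the positive part of the real part of the coordinate attached to $\mu$. Consider the disjoint open sets
\[
\fX^\pm=\{\bar\mu b_+<E,\ \pm\bar v>0\},\qquad\fX^\tr=\{\bar\mu b_+>E\}.
\]
Define $D$ on $\fX^\pm$ as the distance to $m^\pm_{E,\bar\mu}$. On $\fX^\tr$, define it as the distance to the compact set of measures carried by $\cP^\tr$. Put $D=1$ elsewhere. The three open sets have total $\bP$-measure one. The bounded function $D$ is continuous on them and vanishes $\bP$-almost everywhere. Hence the mean $\varepsilon$ of $D(\psi_j)$ over $J$ tends to $0$ along the subsequence.

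For $\bP$-almost every $m\in\fX^\bullet$, the measure $m$ is carried by $\cP^\bullet$. So \eqref{eq:bary} gives $\bP(\fX^\bullet)=\bL(\cP^\bullet)$. It also shows that the image of $\bP|_{\fX^\pm}$ by $(E,\bar\mu)$ is the image of $\bL|_{\cP^\pm}$ by $(e,\mu)$. These limits do not depend on the subsequence, so the convergences hold along the whole sequence. We set
\[
J^\bullet=\{j\in J:\ \psi_j\in\fX^\bullet,\ D(\psi_j)\leq\sqrt\varepsilon\},\qquad\mu_j=\bar\mu(\psi_j).
\]
By Markov's inequality, the condition on $D$ removes $o(\#J)$ indices. Properties (a), (b) and (c) follow. \qed

\subsection{Proof of Theorem~\ref{th:hel}}
Take $\h=1/\beta$, $\rho^2=\beta^{\gamma-2}$ and $I=[0,1]$. Then $\kappa_0=0$ and $\Lambda_j=\beta^2\rho^2E_j$. By \eqref{eq:beta} and Rellich's theorem on analytic families \cite[Chapter VII]{Ka}, there is an eigenbasis for which
\[
\partial_\beta\sqrt{\Lambda_j}=-E_j^{-1/2}\ps{\Pi_A\psi_j}{\psi_j}.
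\]
This is bounded by $\sup|A|$, so the indices with small $E_j$ contribute little. By Theorem~\ref{th:flat} we may replace $\psi_j$ by $u_j$. Along a subsequence, the mean in the statement therefore converges to $\int|c(m)|E(m)^{-1/2}\dd\bP'(m)$.

By Proposition~\ref{p:sign}, $|c(m)|\geq|\int_{\cP^+\cup\cP^-}w\sgn(v)\,\dd m|$ on the support of $\bP'$. By \eqref{eq:bary}, the limit is at least
\[
\Big|\int_{\cP^+\cup\cP^-}|v|A(X)\,e^{-1/2}\,\dd\bL\Big|
=\frac{|\Hel|\int_0^1e^{-1/2}\,\frac e{b_+}\,\dd e}{\frac43\operatorname{Vol}(M)}=\frac{|\Hel|}{2b_+\operatorname{Vol}(M)}\,.
\]
Here we used $\dd v=\dd e/(2|v|)$ for each sign of $v$, and the fact that $\{e\leq1\}$ has Liouville measure $\frac43\operatorname{Vol}(M)$. In the ergodic case, \eqref{eq:const} shows that the limit is $\int|\bar w|e^{-1/2}\dd\bL$. By \eqref{eq:current}, this is the same number. \qed

\subsection{Proof of Theorem~\ref{th:wells}}
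Let $m$ be a quantum limit of vectors $u_j$. By Propositions~\ref{p:limit} and~\ref{p:sign}, it lies on a level $(E,\nu')$ with $E\in I$ and $\nu'$ an odd integer.

Suppose that $\nu'\geq\nu$. Then $m$ lies over $\cW$. The segments of field lines contained in $\cW$ have bounded length, since otherwise, by compactness, $\cW$ would contain a complete line. So $\int_0^tw\,\dd t'$ is bounded along trajectories, and $c(m)=0$ by invariance.

Suppose that $\nu'\leq\nu-2$. The function $A(X)$ has a constant sign. On the support of $m$, so does $w\sgn v$, and
\[
|w\sgn v|\geq c_0:=\min|A(X)|\,\big(E_--(\nu-2)b_+\big)^{1/2}>0 .
\]
By \eqref{eq:rule}, $|c(m)|\geq c_0$.

By compactness, for small $\h$ each $u_j$ is of one of two types. Either $\nu_j\geq\nu-o(1)$ and its current is $o(1)$, or $\nu_j\leq\nu-2+o(1)$ and its current has modulus at least $c_0-o(1)$. By Theorem~\ref{th:flat}, all the $u_j$ of a cluster have the same type. Let $J^\tr$ be the set of $j\in J$ whose cluster is of the first type. Then (b) follows from Theorem~\ref{th:flat}, and the density of $J^\tr$ is given by \eqref{eq:bary}.

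To prove (a), let $u_j$ be of the first type. Let $f,\tilde f\in C_c^\infty(M\setminus\cW)$, with $\tilde f=1$ near the support of $f$. On this support $\nu_jb-E_j$ is bounded below by a positive constant. By \eqref{eq:G} and Lemma~\ref{l:sob}, for some $k$,
\[
\|fu_j\|\leq C\|(V^2+\nu_jb-E_j)fu_j\|\leq C\rho\|\tilde fu_j\|_k+C\h^K .
\]
As $\tilde fu_j=\OO_\infty(1)$, interpolation gives $\|\tilde fu_j\|_k\leq C\|\tilde fu_j\|^{1-1/(4K)}$. So if $\|fu_j\|=\OO(\rho^\alpha)$ for all such $f$, with $0\leq\alpha\leq2K$, the same holds with the exponent $\min(\alpha+\frac12,2K)$. After finitely many steps, $\|fu_j\|=\OO(\h^K)$. A unit vector as in (a) is a combination of $\OO(\h^{-3})$ orthonormal vectors $u_j$ of the first type. It is therefore $\OO(\h^{K-3/2})$ outside $\Omega$. \qed

\subsection{Proof of Theorem~\ref{th:forever}}
For the metric $g_s$, the unit field $X$ is unchanged and the intensity is $b+s$. Multiplication by $(b/(b+s))^{1/2}$ maps $L^2(M,g_s)$ unitarily onto $L^2(M,g)$ and preserves the operators $\Pi_Y$. It turns the magnetic Laplacian of $g_s$ into
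\[
P(s)=\mathcal L_\h+s\mathcal L^\perp_\h+\h^2f_s .
\]
Here $f_s$ is a function depending smoothly on $s$, and $\mathcal L^\perp_\h$ is defined by the form $\int b^{-1}|(-i\h\dd u-Au)_{|X^\perp}|^2\dd q$. Thus $\rho^{-2}\partial_sP\equiv\hat\mu$. Modulo $\rho\cA$, the operator $\hat\mu$ is the same for $g$ and for $g_s$.

For fixed $\h$, apply Lemma~\ref{l:flat} with $n_0=\OO(\h^{-3})$, $C_1=\OO(1)$, $\theta=\h^2$ and $\tau=\h^{N+9}$. The excluded values of $s$ have measure $\OO(\h^{N+1})$. Let $\cE_s$ be the set of small $\h$ for which $s$ is excluded. By Fubini's theorem, $\int_{\cE_s}\h^{-N-1}\dd\h<\infty$ for almost every $s$, which implies \eqref{eq:small}.

Fix such an $s$ and $\h\notin\cE_s$, and use Section~\ref{s:joint} for $g_s$ and $I=[0,E_+]$. By Lemma~\ref{l:flat}, the expectation of $\rho^{-2}\partial_sP$ varies by $\OO(\h^2/\rho^2)=\OO(\rho)$ over the unit vectors of a cluster. Hence the numbers $\nu_j$ of a cluster agree up to $\OO(\rho)$. Let $F$ be a function that is constant on each cluster, and equal there to one of these numbers. By \eqref{eq:joint} and the orthonormality of the $u_j$,
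\[
\|(\hat\mu-F(H))\mathbf 1_{I}(H)\|=\OO(\rho+\h^{K-3/2})=\OO(\rho).
\]
Since $F(H)$ commutes with $e^{itH}$, the theorem follows. \qed

\appendix
\section{The Weyl law}
We prove Proposition~\ref{p:weyl}. The terms of the sum are bounded, and the level sets of $e$ have Liouville measure zero. It thus suffices to treat $\Tr\big(\Op(p)\varphi(H)\big)$ for $\varphi\in C_c^\infty(\R)$.

Fix $q_0\in M$. Use the coordinates $q=\exp_{q_0}(\kappa\rho y)$, with the third axis along $X(q_0)$, and the radial gauge. Since $\kappa\rho=\h/\rho\to0$, the coefficients of $V$, $H$ and $\hat\mu$ converge in $C^\infty_{\mathrm{loc}}(\R^3)$ to those of
\[
V_\infty=-i\partial_{y_3},\qquad H_\infty=V_\infty^2+H_\perp,\qquad H_\perp/b(q_0).
\]
Here $H_\perp$ is the planar magnetic Laplacian with constant field $\kappa_0b(q_0)$.

Let $z\notin\R$, $u\in C_c^\infty(\R^3)$ and $f=(H_\infty-z)u$. We view $u$ and $f$ as functions on $M$, whose volume we divide by $(\kappa\rho)^3$. Then $(H-z)u-f\to0$ in $L^2$, so $(H-z)^{-1}f-u\to0$. Such $f$ are dense in $L^2(\R^3)$, because $H_\infty$ is essentially self-adjoint on $C_c^\infty$. The resolvents thus converge strongly, and the rescaled kernel of $\varphi(H)$ converges to that of $\varphi(H_\infty)$ as a distribution.

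The operators $H^k\varphi(H)H^k$ are uniformly bounded on $L^2$. By interior elliptic estimates, the rescaled kernels are bounded in $C^\infty_{\mathrm{loc}}$, uniformly in $q_0$. They therefore converge in $C^\infty_{\mathrm{loc}}$.

The spectral density of $V_\infty$ per unit length is $\dd v/(2\pi)$. That of $H_\perp/b(q_0)$ per unit area is $b(q_0)\,\dd\mathfrak n(\mu)/(4\pi)$, both for $\kappa_0>0$ and for $\kappa_0=0$. Hence $(\kappa\rho)^3$ times the kernel of $\Op(p)\varphi(H)$ at $(q_0,q_0)$ converges boundedly to
\[
\frac{b(q_0)}{8\pi^2}\iint p(q_0,v,\mu)\,\varphi\big(v^2+\mu b(q_0)\big)\,\dd v\,\dd\mathfrak n(\mu).
\]
We conclude by integrating over $q_0$. \qed

\end{document}
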